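\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hf}{\hat f}
\newcommand{\ip}[1]{\langle \xi,#1\rangle}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}

\title{Oracle inequalities for convex regression and the exact\\ worst-case rate of least squares in every dimension}
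\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Least squares estimators of a convex function of $d$ variables are known to be minimax rate optimal, up to logarithms, for $d\le3$ and suboptimal for $d\ge5$. For $d=4$ the known bounds on their risk are $n^{-1/2}$ from below and $n^{-1/2}\log n$ from above. We prove that the worst-case risk is of order $\sqrt{\log n/n}$, so that least squares is suboptimal in dimension four. We also obtain the exact orders $n^{-4/(d+4)}$ for $d\le3$ and $n^{-2/d}$ for $d\ge5$. The results concern random designs on a polytope and cover the Lipschitz, the bounded and, in the empirical norm, the unrestricted estimator. The proofs carry the projection arguments of \citet{OvdG} over to convex functions and combine them with the fact that inverting the Moreau envelope is a contraction in $L^2$.
\end{abstract}

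\tableofcontents

\section{Introduction}

\subsection{Review of the literature}

\subsubsection{Convex regression}

Let $f^0$ be a convex function on a polytope $\Omega\subset\R^d$, observed with noise at $n$ design points. Given a class $\F$ of convex functions, the least squares estimator is
\begin{equation}\label{eq:lse}
\hf\in\arg\min_{g\in\F}\ \sum_{i=1}^n\bigl(Y_i-g(X_i)\bigr)^2 .
\end{equation}
The usual choices of $\F$ are all convex functions, the uniformly bounded ones, and those that are moreover uniformly Lipschitz. The first choice needs no tuning parameter and goes back to \citet{Hildreth}. Its consistency for $d\ge2$ is due to \citet{SeijoSen} and \citet{LimGlynn}. For $d=1$ its risk is well understood, see \citet{GS15}, \citet{Chatterjee16} and \citet{Bellec}.

Over the bounded and the Lipschitz classes the minimax rate in squared error is $n^{-4/(d+4)}$. For the corresponding least squares estimators, entropy calculations give the upper bounds
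\[
n^{-4/(d+4)}\quad(d\le3),\qquad n^{-1/2}\log n\quad(d=4),\qquad n^{-2/d}\quad(d\ge5),
\]
see \citet{Lim}, \citet{Balazs} and \citet{HanWellner}.

The closest work to ours is \citet{KGGS}. They prove that for $d\ge5$ the worst-case risk is at least $n^{-2/d}$ divided by a power of $\log n$, so that least squares is suboptimal there. They also give the first rates for the unrestricted estimator in all dimensions. These hold on a lattice design and carry further logarithmic factors.

This leaves one dimension undecided. For $d=4$ we know of no lower bound beyond the minimax rate $n^{-1/2}$ and of no upper bound below $n^{-1/2}\log n$. The exact order for $d\ge5$ has also remained open.

\subsubsection{Projection arguments}

\citet{DHL} bound the prediction error of the lasso by projecting the noise onto the span of a few columns of the design. \citet{OvdG} develop this argument for a penalty $\|Df\|_1$. They pick a set $S$ of rows of $D$ and split a candidate signal into two parts. The first lies in the nullspace of the other rows, where the noise is controlled by the dimension. The second is handled by the dual norm inequality, with weights that measure how much noise is left near each row.

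Two features of their argument matter here. The set $S$ need not have anything to do with the true signal. Moreover, for total variation the weights are small next to $S$, which is where a candidate is least constrained.

Convex regression has no penalty. However, the second differences of a convex function are nonnegative and their sum telescopes. A convex Lipschitz function therefore lies in a ball of the form $\|Df\|_1\le C$, and the argument becomes available.

\subsubsection{Gaussian complexities in a critical dimension}

Convex Lipschitz functions have entropy of order $u^{-d/2}$ at scale $u$ \citep{Bronshtein}. For $d=4$ every dyadic scale contributes equally to the entropy integral. This is the source of the factor $\log n$ above.

In such critical cases the entropy does not determine the power of the logarithm. It is $1/2$ for Lipschitz functions in the plane \citep{AKT} and $3/4$ for planar sets normalized by their perimeter \citep{LS,DingWirth}. The sharp upper bounds for these two problems can be proved by embedding the index set in an ellipsoid, see \citet[Chapter~4]{Talagrand}. Convex functions do not lie in the relevant ellipsoid, because their second derivatives are only measures.

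\subsection{Contributions}

Put
\begin{equation}\label{eq:psi}
\psi_n:=\begin{cases}n^{-4/(d+4)},&d\le3,\\ \sqrt{\log n/n},&d=4,\\ n^{-2/d},&d\ge5.\end{cases}
\end{equation}
Our main result, Theorem~\ref{th:exact}, states that the worst-case risk of least squares is of exact order $\psi_n$. In more detail:
\begin{enumerate}
\item In dimension four we improve both the upper and the lower bound to $\sqrt{\log n/n}$. Hence least squares is minimax rate optimal if and only if $d\le3$.
\item For $d\ge5$ we remove the logarithmic loss in the lower bound of \citet{KGGS}.
\item We prove an oracle inequality with leading constant one, in which an arbitrary triangulation of $\Omega$ takes the place of the set $S$. It shows that the unrestricted estimator attains $\psi_n$ in the empirical norm, with no additional logarithm. It also gives fast rates for piecewise affine functions.
\item We show that convex Lipschitz functions are the image of a subset of a Sobolev ellipsoid under an $L^2$ contraction (Lemma~\ref{le:moreau}). This is what makes the sharp upper bound in dimension four possible.
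\end{enumerate}

Several other ingredients are borrowed. Testing least squares at a piecewise affine approximation of a quadratic is the idea of \citet{KGGS}. Dyadic boxes near the boundary appear in \citet{GS13} and \citet{GaoWellner}. Our multiscale perturbation in dimension four is a second order version of the stopping construction of \citet{AKT}, as presented by \citet{Talagrand}. Subtracting a quadratic term from the noise process is standard, see \citet{Chatterjee14} and \citet{Bellec}.

\subsection{Notation}

\textbf{Function classes.} The set of real-valued convex functions on $\Omega$ is $\C$. Its subset of functions with $|g|\le B$ is $\C(B)$, and $\C(B,L)$ consists of the $L$-Lipschitz members of $\C(B)$. We write $\K$ for the set of convex $1$-Lipschitz functions $g:\R^d\to\R$ with $|g(0)|\le1$.

\textbf{Norms.} The Euclidean norm of a vector, or of a matrix or tensor viewed as a vector, is $|\cdot|_2$. The volume of a set $U\subset\R^d$ is $|U|$. With $P$ the design distribution and $P_n$ the empirical measure of the design, we put $\|g\|^2:=\int g^2\,dP$ and $\|g\|_n^2:=\int g^2\,dP_n$. For the noise vector $\xi$ and $I\subset\{1,\dots,n\}$,
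\[
\ip{g}_I:=\sum_{i\in I}\xi_ig(X_i),\qquad \ip{g}:=\sum_{i=1}^n\xi_ig(X_i).
\]

\textbf{Boxes.} A box $b$ is a closed parallelepiped with nonempty interior. We fix an affine bijection $T_b$ from $b$ onto $[-1,1]^d$. The box obtained by dilating $b$ by the factor three about its center is $3b$. The number of design points in $b$ is $N(b)$.

\textbf{Triangulations.} A triangulation is a finite family of $d$-simplices with disjoint interiors and union $\Omega$.

\textbf{Constants.} The letters $c,C$ denote positive constants that may change from line to line. They, and the constants implied by $\lesssim$, $\gtrsim$ and $\asymp$, depend only on $\Omega$ and on the density bounds below. In Section~\ref{se:lower} and Appendix~\ref{ap:lower} they may also depend on $\sigma$, $B$ and $L$.

\subsection{Model assumptions and preliminary definitions}

\subsubsection{Model assumptions}

The set $\Omega\subset\R^d$ is a compact convex polytope with nonempty interior. The design points $X_1,\dots,X_n$, $n\ge3$, are independent with distribution $P$ on $\Omega$, whose density $p$ satisfies $0<p_{\min}\le p\le p_{\max}<\infty$. The responses are
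\[
Y_i=f^0(X_i)+\sigma\xi_i,\qquad i=1,\dots,n,
\]
where $\sigma>0$ and $\xi$ is a standard Gaussian vector independent of the design. We write $\E_\xi$ for the expectation given the design.

The class $\F$ is a convex subset of $\C$ over which the minimum in \eqref{eq:lse} is attained. This holds almost surely for $\C$, $\C(B)$ and $\C(B,L)$. Our results apply to every measurable choice of the minimizer $\hf$.

\subsubsection{Definitions}

\begin{definition}[Regular design]\label{de:regular}
Let $A\ge\max(1,|\Omega|)$ be the constant of Lemma~\ref{le:regular}. The design is \emph{regular} if every box $b\subset\Omega$ satisfies
\[
N(b)\le A(n|b|+\log n),\qquad\text{and}\qquad N(b)\ge n|b|/A\ \text{ whenever }\ n|b|\ge A\log n .
\]
A box $b\subset\Omega$ is \emph{large} if $n|b|\ge2^dA\log n$, and \emph{small} otherwise.
\end{definition}

By Lemma~\ref{le:regular}, the design is regular with probability at least $1-n^{-2}$. The next quantity is our counterpart of the weights of \citet{OvdG}.

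\begin{definition}[Noise level of a box]
For a box $b$ and $I\subset\{i:X_i\in b\}$,
\[
\Lambda(b,I):=\sup_{g\in\K}\bigl|\ip{g\circ T_b}_I\bigr| .
\]
\end{definition}

\begin{definition}[Distance to the affine functions]
For $U\subset\Omega$ and $f\in\C$,
\[
\omega_U(f):=\inf_{a\text{ affine}}\ \sup_{x\in U}|f(x)-a(x)| .
\]
\end{definition}

For $d\ge4$ and $m>0$ we set
\[
\varphi(m):=\begin{cases}\sqrt{m\log n},&d=4,\\ m^{1-2/d},&d\ge5.\end{cases}
\]
Thus $\varphi(n)=n\psi_n$ and $\varphi(nv)=v^{1-2/d}\varphi(n)$ for all $v>0$.

\section{The noise level of a box}\label{se:noise}

\subsection{The Moreau envelope}

The Moreau envelope of $g\in\K$ is
\[
Mg(y):=\min_{x\in\R^d}\bigl\{g(x)+\tfrac12|x-y|_2^2\bigr\}.
\]
We use the following classical facts \citep{Moreau}. The minimizer $\prox_g(y)$ is unique, and it equals $x$ exactly when $y-x$ is a subgradient of $g$ at $x$. The map $\prox_g$ is $1$-Lipschitz. The function $Mg$ is differentiable and its gradient $y-\prox_g(y)$ is $1$-Lipschitz. Since $g$ is $1$-Lipschitz, we also have $|\nabla Mg|_2\le1$ and $g-\frac12\le Mg\le g$.

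So $Mg$ has bounded second derivatives, however rough $g$ is. The next lemma shows that this smoothing does not bring two functions closer together.

\begin{lemma}[Inverting the envelope is a contraction]\label{le:moreau}
For all $g,g'\in\K$,
\[
\int_{[-1,1]^d}(g-g')^2\,dx\ \le\ \int_{[-2,2]^d}(Mg-Mg')^2\,dy .
\]
\end{lemma}

\begin{proof}
At almost every $x\in[-1,1]^d$ the function $g$ is differentiable. For such $x$ put $y(x):=x+\nabla g(x)\in[-2,2]^d$. Then $\prox_g(y(x))=x$, and therefore
\[
Mg(y(x))=g(x)+\tfrac12|x-y(x)|_2^2,\qquad Mg'(y(x))\le g'(x)+\tfrac12|x-y(x)|_2^2 .
\]
Subtracting gives $(g-g')(x)\le(Mg-Mg')(y(x))$.

For a Borel set $E\subset[-2,2]^d$, the set $\{x:y(x)\in E\}$ is contained in $\prox_g(E)$. Its volume is at most $|E|$, because $\prox_g$ is $1$-Lipschitz. The image of Lebesgue measure on $[-1,1]^d$ under $y(\cdot)$ is thus dominated by Lebesgue measure on $[-2,2]^d$. Consequently
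\[
\int_{[-1,1]^d}(g-g')_+^2\,dx\le\int_{[-2,2]^d}(Mg-Mg')_+^2\,dy .
\]
Exchange $g$ and $g'$ and add the two inequalities.
\end{proof}

\begin{remark}
Smoothing a convex body by passing to a parallel body is the classical route to its entropy in the Hausdorff distance \citep{Dudley,Bronshtein}. The envelope is the analogous operation for functions. What we need in addition is the comparison in $L^2$, because it can be inserted into the Sudakov--Fernique inequality.
\end{remark}

\subsection{Bound on the noise level}

\begin{theorem}[Noise level of a box]\label{th:noise}
Let $d\ge4$ and let the design be regular. For every large box $b\subset\Omega$ and every $I\subset\{i:X_i\in b\}$,
\[
\bigl(\E_\xi\Lambda(b,I)^2\bigr)^{1/2}\lesssim\varphi(n|b|).
\]
\end{theorem}

\begin{proof}
See Appendix~\ref{ap:noise}.
\end{proof}

\begin{remark}
For $d\ge5$ this is an entropy calculation. For $d=4$ that calculation gives $\sqrt{n|b|}\,\log n$, and we use the projection argument instead. We cut $b$ into cells with about $\log n$ points each and project onto the functions that are affine on every cell. The antiprojection is bounded by the $\ell_1$ norm of the second differences. On the projected part the Cauchy--Schwarz inequality is too crude, and we replace it by Lemma~\ref{le:moreau}. Both parts turn out to be at most of order $\sqrt{n|b|\log n}$.
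\end{remark}

\section{Oracle inequalities for the least squares estimator}\label{se:oracle}

For $\omega\ge0$ and $m>0$ define
\[
\rho(\omega,m):=\begin{cases}
\sigma^{8/(d+4)}(\omega^2m)^{d/(d+4)},&d\le3,\\
\sigma\omega\sqrt{m\log n},&d=4,\\
\sigma\omega\,m^{1-2/d}+\sigma^2m^{1-4/d},&d\ge5.
\end{cases}
\]

\begin{theorem}[Oracle inequality]\label{th:oracle}
Let the design be regular and let $f^0$ be any function on $\Omega$. For every $f\in\F$ and every triangulation $S_1,\dots,S_k$,
\[
\E_\xi\|\hf-f^0\|_n^2\le\|f-f^0\|_n^2+\frac Cn\sum_{j=1}^k\rho\bigl(\omega_{S_j}(f),n|S_j|\bigr)+C\sigma^2\,\frac{k(\log n)^{d+1}}n .
\]
\end{theorem}

\begin{proof}
See Appendix~\ref{ap:oracle}.
\end{proof}

\begin{remark}
The estimator does not know the triangulation, and the constant $C$ does not depend on the shapes of the simplices. The sum over $j$ corresponds to the penalty on the inactive rows in \citet{OvdG}, and the last term to the dimension of their nullspace.
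\end{remark}

\subsection{Fast rates for piecewise affine functions}

\begin{corollary}\label{co:fast}
Suppose that $f^0\in\F$ is affine on each simplex of a triangulation with $k$ elements. Then
\[
\E\|\hf-f^0\|_n^2\lesssim\sigma^2\,\frac{k(\log n)^{d+1}}n+\sigma^2\Bigl(\frac kn\Bigr)^{4/d}1_{\{d\ge5\}} .
\]
\end{corollary}

\begin{proof}
See Appendix~\ref{ap:oracle}.
\end{proof}

\begin{remark}
Adaptive bounds with these powers of $k/n$ were obtained for lattice designs by \citet{KGGS}. Here the term $(k/n)^{4/d}$ comes without a logarithm.
\end{remark}

\subsection{Slow rates for bounded functions}

\begin{proposition}[Gaussian complexity]\label{pr:complexity}
For $d\ge4$,
\[
\E\sup_{g\in\C(B)}\frac1n|\ip{g}|\lesssim B\psi_n .
\]
\end{proposition}

\begin{corollary}\label{co:slow}
If $f^0\in\F\cap\C(B)$, then
\[
\E\|\hf-f^0\|_n^2\lesssim\frac{\rho(B,n)+\sigma^2(\log n)^{d+1}}n .
\]
If moreover $d\ge4$ and $\F\subset\C(B)$, then $\E\|\hf-f^0\|^2\le\E\|\hf-f^0\|_n^2+CB^2\psi_n$.
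\end{corollary}

\begin{proof}[Proofs of Proposition~\ref{pr:complexity} and Corollary~\ref{co:slow}]
See Appendix~\ref{ap:oracle}.
\end{proof}

For fixed $\sigma$ and $B$, both risk bounds in Corollary~\ref{co:slow} are of order $\psi_n$. The first does not require the estimator to be bounded.

\section{The worst-case risk}\label{se:lower}

From now on $\sigma,B,L\in(0,\infty)$ are fixed, and $n$ is larger than a constant depending on them, on $\Omega$ and on the density bounds.

\subsection{Lower bound}

\begin{theorem}[Lower bound for least squares]\label{th:lower}
Let $\C(B,L)\subset\F$. Then
\[
\sup_{f^0\in\C(B,L)}\E\|\hf-f^0\|_n^2\gtrsim\psi_n .
\]
If $d\ge4$ and $\F\subset\C(B)$, the same holds for $\E\|\hf-f^0\|^2$.
\end{theorem}

\begin{proof}
See Appendix~\ref{ap:lower}.
\end{proof}

\begin{remark}
For $d\ge4$ the signal $f^0$ interpolates a quadratic on a grid of mesh $h\asymp\psi_n^{1/4}$. The quadratic has enough curvature to absorb a perturbation whose inner product with the noise is of order $n\psi_n$. Least squares must do at least as well. On the other hand, a convex function very close to $f^0$ is almost affine inside the cells. It can bend near the faces of the cells, but thin slabs along the faces have a small noise level. Hence $\hf$ cannot stay very close to $f^0$.
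\end{remark}

\subsection{Exact rates}

\begin{theorem}[Worst-case risk of least squares]\label{th:exact}
Let $\C(B,L)\subset\F\subset\C$ and let $\psi_n$ be given by \eqref{eq:psi}. For every $d\ge1$,
\[
\sup_{f^0\in\F\cap\C(B)}\E\|\hf-f^0\|_n^2\asymp\psi_n .
\]
If $d\ge4$ and $\F\subset\C(B)$, then also
\[
\sup_{f^0\in\F}\E\|\hf-f^0\|^2\asymp\psi_n .
\]
\end{theorem}

\begin{proof}
Combine Corollary~\ref{co:slow} and Theorem~\ref{th:lower}.
\end{proof}

\subsection{Comparison with other results}

The table lists the bounds on the worst-case risk of the bounded and the Lipschitz estimators.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|ccc}
&earlier lower bound&earlier upper bound&Theorem~\ref{th:exact}\\\hline
$d\le3$&$n^{-4/(d+4)}$&$n^{-4/(d+4)}$&$n^{-4/(d+4)}$\\
$d=4$&$n^{-1/2}$&$n^{-1/2}\log n$&$n^{-1/2}(\log n)^{1/2}$\\
$d\ge5$&$n^{-2/d}(\log n)^{-C}$&$n^{-2/d}$&$n^{-2/d}$
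\end{tabular}
\end{center}
For $d\le3$ the new statement is the one about the unrestricted estimator, which attains the minimax rate in the empirical norm without any logarithm.

The class $\C(B)$ has $L^2$ entropy of order $u^{-d/2}$ \citep{GaoWellner}. Least squares over a finite net of this class therefore attains the rate $n^{-4/(d+4)}$ in both norms. In dimension four, least squares over the whole class is thus worse than the minimax risk by a factor of exact order $\sqrt{\log n}$.

Lemma~\ref{le:perturbation} shows that Proposition~\ref{pr:complexity} is sharp as well, already for $\C(B,L)$. So the Gaussian complexity of convex functions in dimension four is of order $\sqrt{\log n/n}$, strictly between the Sudakov and the Dudley bound.

\section{Conclusion}

We determined the worst-case rate of least squares in convex regression in every dimension, and found that it is minimax optimal exactly for $d\le3$. The upper and the lower bound rest on the same estimate for the noise level of a box. In the critical dimension that estimate comes from a projection onto piecewise affine functions, followed by a comparison with an ellipsoid through the Moreau envelope.

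Our results have some limits. The constants are not explicit, and the least favorable signal depends on $n$. Lattice designs are not regular in the sense of Definition~\ref{de:regular}, since thin boxes may contain too many or too few points. Domains with a curved boundary are not covered either. It would be interesting to know whether an analogue of Lemma~\ref{le:moreau} settles the critical dimension in the estimation of convex bodies from their support functions.

\appendix

\section{Probability inequalities}

The statements in the first lemma are standard, see \citet{BLM} and \citet{LT}.

\begin{lemma}[Gaussian processes]\label{le:gauss}
Let $\xi$ be standard Gaussian in $\R^N$. Let $V\subset\R^N$ contain $0$ and satisfy $\sup_{v\in V}|v|_2\le R$.
\begin{enumerate}
\item[(i)] The variances of $\sup_{v\in V}\xi^\top v$ and $\sup_{v\in V}|\xi^\top v|$ are at most $R^2$.
\item[(ii)] (Dudley.) Let $H(u)$ be the logarithm of the Euclidean covering number of $V$ at radius $u$. For $0\le\delta\le R$,
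\[
\E\sup_{v\in V}\xi^\top v\lesssim\delta\sqrt N+\int_\delta^R\sqrt{H(u)}\,du .
\]
\item[(iii)] (Sudakov--Fernique.) If two centered Gaussian processes on a finite set satisfy $\E(Z_s-Z_t)^2\le\E(Z'_s-Z'_t)^2$ for all $s,t$, then $\E\max_tZ_t\le\E\max_tZ'_t$.
\item[(iv)] If $I_1,\dots,I_q$ have at most $\bar N$ elements each, then $\E\max_j\sum_{i\in I_j}|\xi_i|\le\bar N+\sqrt{2\bar N\log q}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Symmetrization and contraction, {\citealp[Chapters 4 and 6]{LT}}]\label{le:symm}
If all functions in a class $\mathcal G$ are bounded by $R$ in absolute value, then
\[
\E\sup_{g\in\mathcal G}\bigl|\|g\|_n^2-\|g\|^2\bigr|\lesssim\frac Rn\,\E\sup_{g\in\mathcal G}|\ip{g}| .
\]
\end{lemma}

\begin{lemma}[Entropy, \citealp{Bronshtein}]\label{le:entropy}
For every $u>0$, the logarithm of the covering number of $\K$ at radius $u$, in the supremum norm on $[-1,1]^d$, is at most $Cu^{-d/2}$.
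\end{lemma}

\begin{lemma}[Regularity of the design]\label{le:regular}
There is a constant $A\ge\max(1,|\Omega|)$ for which the inequalities in Definition~\ref{de:regular} hold with probability at least $1-n^{-2}$.
\end{lemma}

\begin{proof}
A box is an intersection of $2d$ half-spaces. Hence boxes pick out at most $n^{C}$ subsets of any $2n$ points. By the relative deviation inequalities of Vapnik and Chervonenkis \citep[Theorem~5.1]{BBL}, with probability at least $1-n^{-2}$ all boxes satisfy
\[
P(b)-P_n(b)\le C\sqrt{P(b)\log n/n},\qquad P_n(b)-P(b)\le C\sqrt{P_n(b)\log n/n}.
\]
These imply $nP(b)/2-C\log n\le N(b)\le2nP(b)+C\log n$. It remains to use $p_{\min}|b|\le P(b)\le p_{\max}|b|$ for $b\subset\Omega$.
\end{proof}

\section{Proofs of Section~\ref{se:noise}}\label{ap:noise}

\subsection{The projection argument in dimension four}

\begin{lemma}\label{le:four}
Cut $[-1,1]^4$ into $k^4$ congruent cubes, called cells. Let $z_1,\dots,z_N\in[-1,1]^4$, and assign each point to one cell that contains it. If no cell receives more than $\bar N$ points, then
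\[
\E\sup_{g\in\K}\sum_{i=1}^N\xi_ig(z_i)\lesssim k^2\Bigl(\bar N+\sqrt{\bar N\log(2k)}\Bigr).
\]
\end{lemma}

\begin{proof}
For a cell $Q$, let $\Pi_Q$ be the orthogonal projection in $L^2(Q)$ onto the affine functions. Expanding in the Legendre basis gives
\begin{equation}\label{eq:legendre}
\sup_Q|\Pi_QF|^2\le\frac{13}{|Q|}\int_QF^2 .
\end{equation}
Define $v(F)\in\R^N$ by $v(F)_i:=\Pi_QF(z_i)$, where $Q$ is the cell of $z_i$. The map $v$ is linear, and its range $V$ has dimension at most $r:=5k^4$. Since $|Q|=16/k^4$, \eqref{eq:legendre} yields
\begin{equation}\label{eq:v}
|v(F)|_2\le k^2\sqrt{\bar N}\,\|F\|_{L^2([-1,1]^4)} .
\end{equation}
We decompose
\[
\sum_i\xi_ig(z_i)=\underbrace{\sum_i\xi_i\bigl(g(z_i)-v(g)_i\bigr)}_{1.}+\underbrace{\xi^\top v(g)}_{2.}.
\]

\emph{1. The antiprojection.} Let $w:=2/k$ be the side length of the cells and let $x_Q$ be the center of $Q$. Put
\[
(Dg)_Q:=\sum_{j=1}^4\bigl\{g(x_Q+2we_j)-2g(x_Q)+g(x_Q-2we_j)\bigr\}\ge0 .
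\]
Let $a_Q$ be an affine minorant of $g$ that touches $g$ at $x_Q$. The cell $Q$ lies in the convex hull of the points $x_Q\pm2we_j$. The nonnegative values of $g-a_Q$ at these eight points add up to $(Dg)_Q$. By convexity, $0\le g-a_Q\le(Dg)_Q$ on $Q$. Since $\Pi_Qa_Q=a_Q$, \eqref{eq:legendre} gives $\sup_Q|g-\Pi_Qg|\le5(Dg)_Q$.

Along a line of cells in direction $e_j$, the $j$th summands of $(Dg)_Q$ telescope. At most four increments of $g$ over a distance $2w$ remain, so the sum along the line is at most $8w$. There are $k^3$ lines in each of the four directions, whence $\|Dg\|_1\le32wk^3=64k^2$.

By the dual norm inequality, the first term is at most $320k^2\max_Q\sum_{i\text{ in }Q}|\xi_i|$ for all $g\in\K$. Lemma~\ref{le:gauss}(iv) bounds the expectation of this as required.

\emph{2. The projection.} Fix a smooth function $\chi_0$ that equals one on $[-2,2]^4$ and has compact support in $(-\pi,\pi)^4$. Let $\theta(g)=(\theta_l(g))_{l\ge1}$ be the coefficients of $\chi_0Mg$ in the real trigonometric orthonormal basis of $L^2([-\pi,\pi]^4)$, ordered by the length of the frequency. In dimension four, the $l$th frequency $f_l\in\mathbb Z^4$ satisfies $l\lesssim(1+|f_l|_2^2)^2$. The functions $\chi_0Mg$, $g\in\K$, have uniformly bounded weak derivatives up to order two. By Parseval's identity there is a constant $C_0$ with
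\begin{equation}\label{eq:ellipsoid}
\sum_{l\ge1}l\,\theta_l(g)^2\le C_0^2\qquad\text{for all }g\in\K .
\end{equation}
By \eqref{eq:v} and Lemma~\ref{le:moreau},
\begin{equation}\label{eq:vtheta}
|v(g)-v(g')|_2\le k^2\sqrt{\bar N}\,|\theta(g)-\theta(g')|_2 .
\end{equation}

Let $\delta:=4C_0/\sqrt r$. Choose a maximal subset $\K_0\subset\K$ whose coefficient sequences have mutual distances greater than $\delta$. It is finite, because the ellipsoid \eqref{eq:ellipsoid} is compact. Every $g\in\K$ has a $g'\in\K_0$ with $|\theta(g)-\theta(g')|_2\le\delta$. If $\xi_V$ denotes the orthogonal projection of $\xi$ onto $V$, then $\xi^\top(v(g)-v(g'))\le|\xi_V|_2\,k^2\sqrt{\bar N}\,\delta$. As $\E|\xi_V|_2\le\sqrt r$, we get
\[
\E\sup_{g\in\K}\xi^\top v(g)\le\E\max_{g\in\K_0}\xi^\top v(g)+4C_0k^2\sqrt{\bar N}.
\]

Write $\theta^r(g)$ for the first $r$ coefficients. By \eqref{eq:ellipsoid}, the remaining ones have Euclidean norm at most $C_0/\sqrt r=\delta/4$. For distinct $g,g'\in\K_0$ it follows that
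\[
|\theta(g)-\theta(g')|_2\le|\theta^r(g)-\theta^r(g')|_2+\delta/2,\quad\text{and so}\quad|\theta(g)-\theta(g')|_2\le2|\theta^r(g)-\theta^r(g')|_2 .
\]
Let $\gamma$ be standard Gaussian in $\R^r$. By \eqref{eq:vtheta}, the Sudakov--Fernique inequality and \eqref{eq:ellipsoid},
\[
\E\max_{g\in\K_0}\xi^\top v(g)\le2k^2\sqrt{\bar N}\;\E\max_{g\in\K_0}\gamma^\top\theta^r(g)\le2C_0k^2\sqrt{\bar N}\;\E\Bigl(\sum_{l\le r}\frac{\gamma_l^2}l\Bigr)^{1/2}.
\]
The last expectation is at most $\sqrt{1+\log r}\lesssim\sqrt{\log(2k)}$.
\end{proof}

\subsection{Proof of the bound on the noise level}

\begin{proof}[Proof of Theorem~\ref{th:noise}]
Let $m:=n|b|$, and let $N$ be the number of elements of $I$, which we may take to be positive. Since $b$ is large, $m\ge\log n$ and $N\le2Am$. Put
\[
V:=\bigl\{(g(T_bX_i))_{i\in I}:g\in\K\bigr\}.
\]
This set contains $0$ and has radius at most $(1+\sqrt d)\sqrt N\lesssim\varphi(m)$. By Lemma~\ref{le:gauss}(i) and the symmetry of $\xi$, it is enough to prove $\E_\xi\sup_{v\in V}\xi^\top v\lesssim\varphi(m)$.

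Let $d\ge5$. Lemma~\ref{le:entropy} gives $H(u)\lesssim(\sqrt N/u)^{d/2}$. Lemma~\ref{le:gauss}(ii) with $\delta=N^{1/2-2/d}$ then gives the bound
\[
C\bigl(\delta\sqrt N+N^{d/8}\delta^{1-d/4}\bigr)\lesssim N^{1-2/d}.
\]

Let $d=4$. Apply Lemma~\ref{le:four} to the points $T_bX_i$, with $k:=\lfloor(m/\log n)^{1/4}\rfloor\ge1$. The preimage of a cell is a box of volume $|b|/k^4\le16\log n/n$. By regularity we may take $\bar N=17A\log n$. Since $\log(2k)\lesssim\log n$, the resulting bound is $Ck^2\log n\lesssim\sqrt{m\log n}$.
\end{proof}

\section{Proofs of Section~\ref{se:oracle}}\label{ap:oracle}

\subsection{Basic inequality}

\begin{lemma}\label{le:basic}
For all $f\in\F$,
\[
n\|\hf-f^0\|_n^2\le n\|f-f^0\|_n^2+2\sigma\ip{\hf-f}-n\|\hf-f\|_n^2 .
\]
In particular, if $f^0\in\F$, then $\sqrt n\,\|\hf-f^0\|_n\le\sigma|\xi|_2$.
\end{lemma}

\begin{proof}
As $\F$ is convex, the minimizer satisfies $\sum_i(Y_i-\hf(X_i))(f-\hf)(X_i)\le0$. Substitute $Y_i=f^0(X_i)+\sigma\xi_i$ and expand the squares. For the second claim take $f=f^0$ and apply the Cauchy--Schwarz inequality.
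\end{proof}

\subsection{Covering a simplex by boxes}

\begin{lemma}\label{le:cover}
Every simplex $S\subset\Omega$ is the union of a family $\B(S)$ of at most $C(\log n)^d$ boxes with the following properties.
\begin{enumerate}
\item[(i)] For every $\alpha>0$, $\sum_{b\in\B(S)}|b|^\alpha\le C_\alpha|S|^\alpha$, where $C_\alpha$ depends only on $\alpha$ and $d$.
\item[(ii)] If $b\in\B(S)$ is large, then $3b$ lies in the interior of $S$. No point belongs to more than $C$ of these dilates.
\item[(iii)] For every $\kappa>0$ there is a compact subset of the interior of $S$ that contains all $b\in\B(S)$ with $|b|\ge\kappa$, for all $n>|S|/\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in S$ have barycentric coordinates $\lambda_0,\dots,\lambda_d$, labeled so that $\lambda_0>0$. Let the coordinates with index $i\ge1$ range over $[(\lambda_i-\lambda_0/d)_+,\lambda_i+\lambda_0/d]$. This defines a box inside $S$ that is a neighborhood of $x$ relative to $S$. By compactness, finitely many such boxes cover $S$. By affine invariance, their number can be taken to depend on $d$ only. Identify each of them with $[0,1]^d$ and subdivide it as follows.

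Let $J:=\lceil\log_2n\rceil$. Partition $[0,1/2]$ into the end interval $[0,2^{-J-1}]$ and the two halves of each interval $[2^{-j-1},2^{-j}]$, $j=1,\dots,J$. Partition $[1/2,1]$ symmetrically. The family $\B(S)$ consists of all products of $d$ such intervals.

The bound on the number of boxes is clear, and (i) follows by summing geometric series. A product with an end interval among its factors has volume at most $|S|/n\le A/n$, so it is small. The threefold dilate of a half of $[2^{-j-1},2^{-j}]$ lies in $[2^{-j-2},5\cdot2^{-j-2}]\subset(0,1)$. A point belongs to the latter interval for at most three values of $j$. This proves (ii). Finally, a box with $|b|\ge\kappa>|S|/n$ has no end interval as a factor, and its indices $j$ are bounded in terms of $\kappa$. This proves (iii).
\end{proof}

\subsection{Bound on the increments of the empirical process}

In this subsection the design is regular, $b$ is a large box with $3b\subset\Omega$, and $I\subset\{i:X_i\in b\}$. The measure $\nu$ is either $P_n$ or $P$. We put
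\[
\mu_b(g):=\Bigl(\frac1{|b|}\int_{3b}g^2\,d\nu\Bigr)^{1/2}.
\]
Since $\nu(3b)\lesssim|b|$, we have $\mu_b(g)\lesssim\sup_{3b}|g|$.

\begin{lemma}\label{le:local}
There is a constant $C_1$ such that every $g\in\C$ coincides on $b$ with $C_1\mu_b(g)\,\tilde g\circ T_b$ for some $\tilde g\in\K$.
\end{lemma}

\begin{proof}
Use the coordinates given by $T_b$, in which $3b=[-3,3]^d$. Since $b$ is large, every unit cube in $[-3,3]^d$ has $\nu$-measure at least $c|b|$. It therefore contains a point where $|g|\le R:=C\mu_b(g)$.

Choose such a point in each of the $2^d$ corner cubes $\prod_j\pm[2,3]$. For every $u\in\R^d$, one of these points has inner product at least $2\|u\|_1$ with $u$. Their convex hull thus contains $[-2,2]^d$, and $g\le R$ there.

Choose also $z\in[-\frac12,\frac12]^d$ with $|g(z)|\le R$. For $x\in[-2,2]^d$, the point $x':=z-(x-z)/2$ lies in $[-2,2]^d$ and $z=(x+2x')/3$. Hence $g(x)\ge3g(z)-2g(x')\ge-5R$.

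It follows that all subgradients of $g$ at points of $[-1,1]^d$ have norm at most $6R$. The supremum of the corresponding affine minorants is convex and $6R$-Lipschitz on $\R^d$. It agrees with $g$ on $[-1,1]^d$ and is bounded by $5R$ at the origin.
\end{proof}

\begin{lemma}\label{le:increments}
For all $f,g\in\C$ and $K>0$,
\[
\ip{g-f}_I\le Kn\int_{3b}(g-f)^2\,d\nu+C\,\omega_{3b}(f)\,\Lambda(b,I)+\frac{C\,\Lambda(b,I)^2}{Kn|b|}.
\]
\end{lemma}

\begin{proof}
Let $a$ be affine with $|f-a|\le2\omega_{3b}(f)$ on $3b$. Both $f-a$ and $g-a$ are convex, and
\begin{equation}\label{eq:mu}
\mu_b(f-a)\lesssim\omega_{3b}(f),\qquad\mu_b(g-a)\lesssim\omega_{3b}(f)+\mu_b(g-f).
\end{equation}
Lemma~\ref{le:local}, applied to each of them, gives
\[
\ip{g-f}_I\le C\Lambda(b,I)\bigl(\omega_{3b}(f)+\mu_b(g-f)\bigr).
\]
Now use $xy\le Kn|b|\,x^2+y^2/(4Kn|b|)$ with $x=\mu_b(g-f)$ and $y=C\Lambda(b,I)$.
\end{proof}

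\begin{lemma}\label{le:offset}
Let $d\ge1$, $f\in\C$ and $\tau\in(0,1]$. Then
\[
\E_\xi\sup_{g\in\C}\Bigl\{2\sigma\ip{g-f}_I-\tau\sum_{X_i\in3b}(g-f)^2(X_i)\Bigr\}\le\frac C\tau\Bigl\{\rho\bigl(\omega_{3b}(f),n|b|\bigr)+\sigma^2\log n\Bigr\}.
\]
\end{lemma}

\begin{proof}
Take $\nu=P_n$, and write $m:=n|b|$ and $\omega:=\omega_{3b}(f)$.

For $d\ge4$, apply Lemma~\ref{le:increments} with $K=\tau/(2\sigma)$ and then Theorem~\ref{th:noise}. The resulting bound is $C\sigma\omega\varphi(m)+C\sigma^2\varphi(m)^2/(\tau m)$. Here $\varphi(m)^2/m$ equals $\log n$ if $d=4$ and $m^{1-4/d}$ if $d\ge5$.

For $d\le3$, put $t^2:=\rho(\omega,m)+\sigma^2$ and $s(g)^2:=\sum_{X_i\in3b}(g-f)^2(X_i)$. Let
\[
Z:=\sup\bigl\{\ip{g-f}_I:g\in\C,\ s(g)\le t\bigr\}\ge0 .
\]
By \eqref{eq:mu} and Lemma~\ref{le:local}, the functions $g-a$ occurring here agree on $b$ with members of $C(\omega+t/\sqrt m)\,\K\circ T_b$. By Lemma~\ref{le:entropy}, the set of vectors $((g-f)(X_i))_{i\in I}$ has entropy $H(u)\lesssim((\omega\sqrt m+t)/u)^{d/2}$. Its radius is at most $t$. Lemma~\ref{le:gauss}(ii) with $\delta=0$ gives
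\[
\E_\xi Z\lesssim(\omega\sqrt m)^{d/4}t^{1-d/4}+t\lesssim t^2/\sigma,
\]
where the last step uses the definition of $t$. By Lemma~\ref{le:gauss}(i) and $t\ge\sigma$, also $\E_\xi Z^2\lesssim t^4/\sigma^2$.

If $s(g)>t$, then $f+(t/s(g))(g-f)$ is convex, so that $\ip{g-f}_I\le Zs(g)/t$. The supremum in the lemma is therefore at most $2\sigma Z+\sigma^2Z^2/(\tau t^2)$, whose expectation is at most $Ct^2/\tau$.
\end{proof}

\subsection{Proof of the oracle inequalities}

\begin{proof}[Proof of Theorem~\ref{th:oracle}]
Consider the boxes in $\B(S_1),\dots,\B(S_k)$. Assign every design point to one box that contains it, and let $I_b$ be the set of indices assigned to $b$. By Lemma~\ref{le:cover}(ii), there is a constant $\tau\in(0,1]$ such that every function $\Delta$ satisfies
\[
n\|\Delta\|_n^2\ge\tau\sum_{b\text{ large}}\ \sum_{X_i\in3b}\Delta(X_i)^2+\tau\sum_{b\text{ small}}\ \sum_{i\in I_b}\Delta(X_i)^2 .
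\]
We take $\Delta=\hf-f$ and bound $2\sigma\ip{\Delta}-n\|\Delta\|_n^2$ box by box.

A small box contains at most $C\log n$ points. It contributes at most $(\sigma^2/\tau)\sum_{i\in I_b}\xi_i^2$, whose expectation is at most $C\sigma^2\log n$.

A large box $b\in\B(S_j)$ has $3b\subset S_j$. By Lemma~\ref{le:offset}, it contributes at most $C\rho(\omega_{S_j}(f),n|b|)+C\sigma^2\log n$ in expectation.

The function $m\mapsto\rho(\omega,m)$ is a nonnegative combination of at most two positive powers of $m$. So Lemma~\ref{le:cover}(i) gives $\sum_{b\in\B(S_j)}\rho(\omega,n|b|)\lesssim\rho(\omega,n|S_j|)$. There are at most $Ck(\log n)^d$ boxes in all. Lemma~\ref{le:basic} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:fast}]
By Lemmas~\ref{le:regular} and~\ref{le:basic}, irregular designs contribute at most $\sigma^2n^{-2}$ to the risk. On regular designs apply Theorem~\ref{th:oracle} with $f=f^0$, for which all $\omega_{S_j}(f)$ vanish. If $d\ge5$, H\"older's inequality gives $\sum_j(n|S_j|)^{1-4/d}\le k^{4/d}(n|\Omega|)^{1-4/d}$.
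\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:complexity}]
Irregular designs contribute at most $Bn^{-2}$. On a regular design, fix a triangulation of $\Omega$ and assign the points to boxes as above. By Lemma~\ref{le:local},
\[
\sup_{g\in\C(B)}|\ip{g}|\le CB\sum_{b\text{ large}}\Lambda(b,I_b)+B\sum_{b\text{ small}}\ \sum_{i\in I_b}|\xi_i| .
\]
By Theorem~\ref{th:noise} and Lemma~\ref{le:cover}(i), the expectation of the right hand side is at most
\[
CB\varphi(n)\sum_b|b|^{1-2/d}+CB(\log n)^{d+1}\lesssim B\varphi(n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:slow}]
Apply Theorem~\ref{th:oracle} with $f=f^0$ and a fixed triangulation, and note that $\omega_{S_j}(f^0)\le B$. Irregular designs again contribute at most $\sigma^2n^{-2}$. The second claim follows from Lemma~\ref{le:symm} for $\mathcal G=\C(B)-f^0$ and Proposition~\ref{pr:complexity}.
\end{proof}

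\section{Proofs of Section~\ref{se:lower}}\label{ap:lower}

Fix a cube $Q_0\subset\Omega$. Fix a smooth function $\chi\ge0$ with compact support in $(0,1)^d$ that is positive on $[\frac14,\frac34]^d$. Scale it so that $\chi$ and its derivative tensors of order at most three have norm at most one.

For a cube $Q=z+s[0,1]^d$ put $\chi_Q(x):=s^2\chi((x-z)/s)$. Then
\begin{equation}\label{eq:bump}
0\le\chi_Q\le s^2,\qquad|\nabla\chi_Q|_2\le s,\qquad|\nabla^2\chi_Q|_2\le1,\qquad\nabla^2\chi_Q\text{ is }s^{-1}\text{-Lipschitz}.
\end{equation}
Moreover $\chi_Q\ge cs^2$ on the concentric cube of side $s/2$, which we call the middle of $Q$.

\subsection{A perturbation correlated with the noise}

\begin{lemma}\label{le:perturbation}
Let $d\ge4$. For large $n$ there is a smooth function $u$ on $\R^d$, depending on the design and the noise, such that
\[
\sup|\nabla^2u|_2\le1,\qquad\sup|\nabla u|_2\le1,\qquad\sup u^2\le\epsilon_n\psi_n,\qquad\E\ip{u}\ge c_0\varphi(n).
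\]
Here $c_0>0$ is a constant and $\epsilon_n\to0$ is deterministic.
\end{lemma}

\begin{proof}
\emph{The case $d\ge5$.} Cut $Q_0$ into congruent cubes $Q$ of side $s\asymp n^{-1/d}$, and let $u:=\sum_Q\sign(\ip{\chi_Q})\chi_Q$. The three uniform bounds follow from \eqref{eq:bump}, since the supports are disjoint and $s^4=o(\psi_n)$. The middle of each cube contains a design point with probability at least $c$. Therefore
\[
\E\ip{u}=\sqrt{2/\pi}\,\sum_Q\E\Bigl(\sum_i\chi_Q(X_i)^2\Bigr)^{1/2}\gtrsim s^{-d}s^2\asymp n^{1-2/d}.
\]

\emph{The case $d=4$.} If the design is not regular, put $u:=0$. From now on we condition on a regular design.

Let $\mathcal Q_j$ be the partition of $Q_0$ into half-open dyadic cubes of generation $j$, and let $s_j$ be their side length. We use the generations with $n^{-1/5}\le s_j\le n^{-1/6}$. Their number is $\ell\asymp\log n$.

For $Q\in\mathcal Q_j$, fix two different children $Q',Q''\in\mathcal Q_{j+1}$. Let $N'$ and $N''$ be the numbers of design points in them. By regularity, for large $n$, both $N'$ and $N''$ are of order $ns_j^4$, and so is the number of points in the middle of $Q'$. Define $H_Q\in\R^n$ by
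\[
(H_Q)_i:=\Bigl(\frac{N'N''}{N'+N''}\Bigr)^{1/2}\Bigl(\frac{1_{\{X_i\in Q'\}}}{N'}-\frac{1_{\{X_i\in Q''\}}}{N''}\Bigr).
\]
Each $H_Q$ has unit length, sums to zero, and is constant on every child of $Q$. These vectors are thus orthonormal, and the variables $\zeta_Q:=\xi^\top H_Q$ are independent and standard Gaussian.

We build $u=\sum_ju_j$ from coarse to fine generations. With $u_{<j}$ the sum over the earlier generations, set
\[
u_j:=\frac1{8\sqrt\ell}\sum_{Q\in\mathcal Q_j}e_Q\sign(\zeta_Q)\,\chi_{Q'},\qquad e_Q:=1\Bigl\{\sup_{x\in Q}|\nabla^2u_{<j}(x)|_2\le\tfrac12\Bigr\}.
\]

Given $x$, consider the last generation in which the cube containing $x$ has $e_Q=1$. This shows $|\nabla^2u(x)|_2\le\frac12+\frac18\le1$. By \eqref{eq:bump} and geometric summation, $|\nabla u|_2\lesssim n^{-1/6}$ and $u^2\lesssim n^{-2/3}=o(\psi_n)$.

Next we show that $e_Q=1$ with probability at least $3/4$. Let $z$ be the center of $Q\in\mathcal Q_j$. The matrices $\nabla^2u_i(z)$ are martingale differences in $i$, of norm at most $1/(8\sqrt\ell)$. Hence $\E_\xi|\nabla^2u_{<j}(z)|_2^2\le1/64$. By Chebyshev's inequality, $|\nabla^2u_{<j}(z)|_2\le1/4$ with probability at least $3/4$. For $x\in Q$ we have $|x-z|_2\le s_j$, so that \eqref{eq:bump} gives
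\[
|\nabla^2u_{<j}(x)-\nabla^2u_{<j}(z)|_2\le\frac1{8\sqrt\ell}\sum_{i<j}\frac{2s_j}{s_i}\le\frac14 .
\]
The claim follows.

Finally, write the vector $(\chi_{Q'}(X_i))_i$ as $\gamma_QH_Q+w_Q$ with $w_Q$ orthogonal to $H_Q$. Then
\[
\gamma_Q=\Bigl(\frac{N'N''}{N'+N''}\Bigr)^{1/2}\frac1{N'}\sum_i\chi_{Q'}(X_i)\gtrsim\sqrt{ns_j^4}\;s_j^2 .
\]
The pair $(e_Q,\xi^\top w_Q)$ depends only on the component of $\xi$ orthogonal to $H_Q$, so it is independent of $\zeta_Q$. Therefore
\[
\E_\xi\bigl[e_Q\sign(\zeta_Q)\ip{\chi_{Q'}}\bigr]=\sqrt{2/\pi}\;\gamma_Q\,\E_\xi e_Q\gtrsim\sqrt n\,s_j^4 .
\]
Generation $j$ has of order $s_j^{-4}$ cubes, so $\E_\xi\ip{u_j}\gtrsim\sqrt{n/\ell}$. Summing over the $\ell$ generations gives $\E_\xi\ip{u}\gtrsim\sqrt{n\ell}\asymp\varphi(n)$. The design is regular with probability at least $1/2$, which proves the lemma.
\end{proof}

\subsection{The empirical process near a piecewise affine function}

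For $h\in(0,1]$, let $q_h:\R\to\R$ be the piecewise linear function that equals $t^2$ at the points $t\in h\mathbb Z$. Put
\[
f_h(x):=\beta\sum_{j=1}^dq_h(x_j).
\]
This function is convex and affine on every cell of the grid $h\mathbb Z^d$. It satisfies $0\le f_h(x)-\beta|x|_2^2\le\beta dh^2/4$.

We fix $\beta>0$ so small that $\C(B,L)$ contains all $f_h$, $h\le1$, as well as all functions $\beta(|x|_2^2+u(x))$ for which $|u|$, $|\nabla u|_2$ and $|\nabla^2u|_2$ are bounded by one.

\begin{lemma}\label{le:near}
Let $d\ge4$ and $a,\eta>0$, and put $h:=(a\psi_n)^{1/4}$. There is a $K<\infty$ such that, for large $n$ and every regular design,
\[
\E_\xi\sup_{g\in\C}\bigl\{\ip{g-f_h}-Kn\|g-f_h\|_n^2\bigr\}\le\eta\varphi(n)
\]
and
\[
\E_\xi\sup_{g\in\C(B)}\bigl\{\ip{g-f_h}-Kn\|g-f_h\|^2\bigr\}\le\eta\varphi(n).
\]
\end{lemma}

\begin{proof}
Let $\nu=P_n$ for the first claim and $\nu=P$ for the second. Let $\kappa\le1/3$ be the reciprocal of an integer, to be chosen below. Constants written $C_\kappa$ may depend on $\kappa$, and all other constants do not.

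\emph{The boxes.} Fix a triangulation of $\Omega$ and consider the boxes given by Lemma~\ref{le:cover}. Those of volume less than $\kappa$ are said to be of type~I. By Lemma~\ref{le:cover}(iii), the others lie in a fixed compact subset $\Omega_\kappa$ of the interior of $\Omega$.

At most $Ch^{-d}$ cells $Q$ of the grid $h\mathbb Z^d$ meet $\Omega_\kappa$. For large $n$ they all satisfy $3Q\subset\Omega$. We cover each of them by two further types of boxes.
\begin{itemize}
\item Type II: cut $Q$ into cubes of side $\kappa h$ and keep those that do not touch the boundary of $Q$. For such a cube $3b\subset Q$, so $\omega_{3b}(f_h)=0$.
\item Type III: take the $2d$ slabs of thickness $\kappa h$ along the faces of $Q$. For such a slab $|b|=\kappa h^d$ and $3b\subset3Q$. Since $f_h$ is within $Ch^2$ of a fixed quadratic, $\omega_{3b}(f_h)\lesssim h^2$.
\end{itemize}
The boxes of the three types cover $\Omega$. Since $nh^d\ge a^{d/4}\sqrt n$, those of types II and III are large for large $n$. No point lies in more than $C_\kappa$ of the dilates $3b$ of large boxes. Assign every design point to one box containing it, and let $I_b$ be the resulting index sets.

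\emph{Small boxes.} They contain at most $C(\log n)^{d+1}$ points in total. Let $I_0$ be the set of indices assigned to them. If $\nu=P_n$, we use
\[
\ip{g-f_h}_{I_0}\le n\|g-f_h\|_n^2+\tfrac14\sum_{i\in I_0}\xi_i^2 .
\]
If $\nu=P$, we use $\ip{g-f_h}_{I_0}\le2B\sum_{i\in I_0}|\xi_i|$. In both cases the sum over $I_0$ has expectation $o(\varphi(n))$.

\emph{Large boxes.} Apply Lemma~\ref{le:increments} with a parameter $K'\ge1$ to every large box, and then Theorem~\ref{th:noise}. With $K:=C_\kappa K'+1$, the expected supremum in the lemma is at most
\begin{equation}\label{eq:near}
C\varphi(n)\sum_{b\text{ large}}\omega_{3b}(f_h)\,|b|^{1-2/d}+\frac C{K'}\,\frac{\varphi(n)^2}n\sum_{b\text{ large}}|b|^{1-4/d}+o(\varphi(n)).
\end{equation}

Consider the first sum. Type I boxes have $\omega_{3b}(f_h)\le B$ and $|b|^{1-2/d}\le\kappa^{1/4}|b|^{1/4}$. By Lemma~\ref{le:cover}(i) they contribute at most $C\kappa^{1/4}$. Type II boxes contribute nothing. Type III boxes contribute at most
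\[
Ch^{-d}\cdot h^2\cdot(\kappa h^d)^{1-2/d}\le C\kappa^{1/2}.
\]
We fix $\kappa$ so that the first term of \eqref{eq:near} is at most $\eta\varphi(n)/3$.

Consider the second sum. By Lemma~\ref{le:cover}, type I boxes contribute at most $C(\log n)^4$ if $d=4$ and at most $C$ if $d\ge5$. Since $\varphi(n)/n=\psi_n$, their share of \eqref{eq:near} is $o(\varphi(n))$. Types II and III contribute at most $C_\kappa h^{-d}h^{d-4}=C_\kappa/(a\psi_n)$. Their share of \eqref{eq:near} is thus at most $C_\kappa\varphi(n)/(aK')$, which is at most $\eta\varphi(n)/3$ once $K'$ is large enough.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
\emph{The case $d\ge4$.} Let $u$ and $c_0$ be as in Lemma~\ref{le:perturbation}. Put
\[
c_1:=\beta c_0,\qquad a:=\frac{\sigma c_1}{\beta^2d^2},\qquad h:=(a\psi_n)^{1/4},\qquad f^0:=f_h,\qquad\tilde f(x):=\beta\bigl(|x|_2^2+u(x)\bigr).
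\]
For large $n$, both $f^0$ and $\tilde f$ belong to $\C(B,L)\subset\F$, and $|\tilde f-f^0|\le\beta dh^2$. Hence
\[
n\|\tilde f-f^0\|_n^2\le\beta^2d^2nh^4=\sigma c_1\varphi(n).
\]
The function $\beta|x|_2^2-f^0(x)$ does not depend on the noise, so $\E\ip{\tilde f-f^0}=\beta\,\E\ip{u}\ge c_1\varphi(n)$.

The residual sum of squares of $\hf$ is at most that of $\tilde f$. Expanding both and dropping the term $-n\|\hf-f^0\|_n^2$, we obtain
\[
2\sigma\ip{\hf-f^0}\ge2\sigma\ip{\tilde f-f^0}-n\|\tilde f-f^0\|_n^2 .
\]
Taking expectations gives
\begin{equation}\label{eq:df}
\E\ip{\hf-f^0}\ge c_1\varphi(n)/2 .
\end{equation}

By Lemma~\ref{le:basic}, $\ip{\hf-f^0}\le\sigma|\xi|_2^2$. So irregular designs contribute at most $\sigma/n$ to the left hand side of \eqref{eq:df}. On regular designs we use Lemma~\ref{le:near} with $\eta=c_1/4$. This yields
\[
c_1\varphi(n)/2\le Kn\,\E\|\hf-f^0\|_n^2+c_1\varphi(n)/4+\sigma/n .
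\]
For large $n$ it follows that $\E\|\hf-f^0\|_n^2\ge c_1\psi_n/(8K)$. If $\F\subset\C(B)$, the second inequality of Lemma~\ref{le:near} gives the same bound for $\E\|\hf-f^0\|^2$.

\emph{The case $d\le3$.} This is the usual hypercube argument, and it applies to every estimator. Cut $Q_0$ into congruent cubes $Q$ of side $s\asymp n^{-1/(d+4)}$. Let
\[
f^0(x)=\beta\Bigl(|x|_2^2+\sum_Q\vartheta_Q\chi_Q(x)\Bigr)\in\C(B,L),
\]
where the $\vartheta_Q$ are independent and uniform on $\{0,1\}$. On a regular design, the vectors $(\beta\chi_Q(X_i))_i$ have disjoint supports and squared norms of order $ns^{d+4}\asymp1$. Each $\vartheta_Q$ is therefore observed in Gaussian noise at a bounded signal-to-noise ratio, and its expected posterior variance is at least $c$. The Bayes risk for the loss $n\|\cdot-f^0\|_n^2$ is thus at least $cs^{-d}$. The design is regular with probability at least $1/2$, so the maximal risk is at least $cs^{-d}/n\asymp n^{-4/(d+4)}$.
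\end{proof}

\end{document}
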